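\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\wh}{\widehat}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\Ent{\mathbf{H}}

\begin{document}

\title[Functions with small spectral norm]{An almost exponential bound for boolean functions with small spectral norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M \geq 2$ and let $f : \F_2^n \to \Z$ satisfy $\sum_r |\wh{f}(r)| \leq M$. We show that
\[ f = \sum_{j=1}^L \pm 1_{H_j} \]
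for some subgroups $H_j$ of $\F_2^n$, with $L \leq 2^{CM\log M}$. For boolean functions Green and Sanders obtained a doubly exponential bound on $L$, which Sanders later reduced to $\exp(M^{3+o(1)})$.
\end{abstract}

\maketitle

\section{Introduction}

Write $G = \F_2^n$ and $\chi_r(x) := (-1)^{r^Tx}$. The Fourier transform and the \emph{spectral norm} of a function $f$ on $G$ are
\[ \wh{f}(r) := \E_{x \in G} f(x)\chi_r(x), \qquad \|f\|_A := \sum_{r} |\wh{f}(r)|. \]
The characteristic function of a subgroup has spectral norm $1$. A signed sum of $L$ such functions is therefore integer-valued and has spectral norm at most $L$. Green and Sanders \cite{GS}, in a quantitative counterpart to Cohen's idempotent theorem \cite{Coh}, showed that every boolean function of bounded spectral norm arises in this way with $L$ bounded. This leaves the following problem.

\begin{question}
How many terms $\pm 1_H$ are needed to represent a boolean, or more generally an integer-valued, function of spectral norm at most $M$?
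\end{question}

The bound in \cite{GS} is $2^{2^{CM^4}}$. The best bound in the literature, to our knowledge, is $\exp(M^{3+o(1)})$, due to Sanders \cite{San19}. We replace the exponent $3$ by $1$.

\begin{theorem}[Main theorem]\label{main}
Let $M \geq 2$, and let $f : G \to \Z$ be a function with $\|f\|_A \leq M$. Then there are subgroups $H_1,\dots,H_L \leq G$ such that
\[ f = \sum_{j=1}^L \pm 1_{H_j} \qquad \text{and} \qquad L \leq M^{CM}, \]
where $C$ is an absolute constant.
\end{theorem}

\emph{Remarks.} We use the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}, which postdates \cite{San19}. Substituting it into that paper does not by itself lower the exponent. As Sanders points out, the $3$ arises there twice, once from Freiman's theorem and once from a separate continuity argument.

Weaker bounds are known in greater generality. Green and Sanders treated all locally compact abelian groups in \cite{GS2}, and Sanders \cite{San20} obtained $\exp(M^{4+o(1)})$ cosets in finite abelian groups. Recently Carenini obtained $\exp(O(M^4))$ in all finite groups, using the work of Beke, Goh, Hatami, Jaffe and Naylor on Schur multipliers; see \cite[\S 4]{BGHJN}.

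If the bound may depend on $n$, then the work of Shpilka, Tal and Volk \cite{STV} on parity decision trees gives $L \leq 2^{O(M^2)}n^{O(M)}$ for boolean functions. Half of our proof consists of an estimate of this type.

\begin{theorem}[A bound in low dimension]\label{lowdim}
Under the hypotheses of Theorem \ref{main}, one may take $L \leq ((n+1)M)^{CM}$.
\end{theorem}

The other half is a reduction to the case $n \leq M^C$. It follows the plan of \cite{GS}, which is to find a subgroup on which $f$ concentrates, average $f$ over a slightly smaller subgroup, and subtract. In \cite{GS} and \cite{San19} the average is close to an integer-valued function only in the uniform norm, and so the induction has to carry errors which are exponentially small in $M$. In \S\ref{sec-round} we use the identity $e^{2\pi i f} = 1$ to make the average close to an integer-valued function \emph{in the spectral norm}. We can then round it, and the induction never leaves the integer-valued functions. The reduction is completed in \S\S\ref{sec-conc}--\ref{sec-reduce}.

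Theorem \ref{lowdim} is proved by induction on $n$. As in \cite{STV}, we break $f$ into functions of fewer variables, all but one of which are simpler than $f$ by a definite amount. The argument of \cite{STV} relies on the quadratic equation satisfied by a boolean function, and in general it gains only about $1/M$ in a step. We gain an absolute constant. If $f$ is sparse, this is done by restricting to the cosets of a suitable subgroup (\S\ref{sec-sparse}). Otherwise we add or subtract the restrictions of $f$ to two parallel hyperplanes, and measure the gain with a concave modification of the spectral norm (\S\ref{sec-main}).

In \S\ref{sec-remarks} we discuss what remains open. We also give a short proof of a conjecture of Sanders \cite{San07} about sets of density close to $1/3$.

\section{Notation}

All our groups are finite vector spaces over $\F_2$. Each is given its own uniform probability measure, and its dual is given counting measure. We put $\mu(S) := |S|/|G|$ for $S \subseteq G$. The spectral norm makes sense for complex-valued functions, and satisfies $\|f\|_\infty \leq \|f\|_A$ and $\|fg\|_A \leq \|f\|_A\|g\|_A$. For integer-valued $f$ we shall repeatedly use the inequalities
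\begin{equation}\label{integer}
\|\wh{f}\|_\infty \leq \|f\|_1 \leq \|f\|_2^2,
\end{equation}
and the fact that $\|f\|_A \geq 1$ unless $f = 0$.

Let $H \leq G$, with annihilator $H^\perp \leq \wh{G}$. Following \cite{GS} we write $\psi_H f(x) := \E_{y \in x+H} f(y)$, so that $(\psi_H f)^\wedge = \wh{f}\,1_{H^\perp}$. We identify the elements $\gamma$ of $\wh{H}$ with the cosets of $H^\perp$. If $W = y + H$, then $f|_W$ denotes the function $x \mapsto f(y+x)$ on $H$. Its Fourier transform is
\begin{equation}\label{restrict}
(f|_W)^\wedge(\gamma) = \sum_{r \in \gamma} \wh{f}(r)\chi_r(y).
\end{equation}
In particular $\|f|_W\|_A \leq \|f\|_A$. A different choice of $y \in W$ merely translates $f|_W$, which will never matter.

An \emph{atom} is a function $\pm\chi_r 1_W$ with $W$ a coset of a subgroup. For $f : G \to \Z$, let $\ell(f)$ be the least number of atoms with sum $f$. This quantity is subadditive, and it does not increase if we multiply $f$ by $\pm \chi_r$, extend it by zero from a coset, or pull it back from a quotient. An atom is a signed sum of at most two characteristic functions of cosets, and $1_{t+H} = 1_{H \cup (t+H)} - 1_H$ for $t \notin H$. Hence $f$ is a sum of at most $4\ell(f)$ functions $\pm 1_H$, and it is enough to bound $\ell(f)$.

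The letter $C$ stands for a positive absolute constant which may differ between occurrences. The absolute constants $C_0$, $C_1$, $\theta$ and $c$ keep their values once they have been introduced.

\section{Rounding in the spectral norm}\label{sec-round}

The following notion strengthens that of \emph{spectral support} in \cite{GS}, which is the special case where $\Gamma/U^\perp$ is required to be one-dimensional.

\begin{definition}[Diffuseness]
Let $\eta > 0$ and $U \leq G$. A function $f : G \to \R$ is \emph{$\eta$-diffuse} on $U$ if
\[ \sum_{r \in \Gamma \setminus U^\perp} |\wh{f}(r)| \leq \eta \dim(\Gamma/U^\perp) \]
for every subgroup $\Gamma$ with $U^\perp \leq \Gamma \leq \wh{G}$.
\end{definition}

The stronger property costs no more to arrange than the weaker one.

\begin{lemma}[Making a function diffuse]\label{find}
Let $\|f\|_A \leq M$, $H \leq G$ and $\eta > 0$. Then $f$ is $\eta$-diffuse on some $U \leq H$ with $\dim(H/U) \leq M/\eta$.
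\end{lemma}

\begin{proof}
Choose $U \leq H$ to maximise $\sum_{r \in U^\perp}|\wh{f}(r)| - \eta\dim(H/U)$. The maximum is non-negative, as one sees by trying $H$, so $\eta \dim(H/U) \leq M$. Comparing $U$ with its subgroups $\Gamma^\perp$ shows that $f$ is $\eta$-diffuse on $U$.
\end{proof}

Diffuseness makes the characters outside $U^\perp$ behave like independent signs on $U$. To see this we use Edmonds's description of the matroid polytope \cite{Edm} (see also \cite[Chapter 40]{Sch}), in the following special case.

\begin{theorem}[Edmonds]\label{edmonds}
Let $E$ be a finite vector space, and let $b : E \to [0,\infty)$ satisfy $\sum_{\gamma \in S} b(\gamma) \leq \dim \langle S \rangle$ for all $S \subseteq E$. Then $b$ is a convex combination of the characteristic functions of linearly independent subsets of $E$.
\end{theorem}

\begin{lemma}[Consequences of diffuseness]\label{subgauss}
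Suppose that $f : G \to \R$ is $\eta$-diffuse on $U$ and that $\|f\|_A \leq M$. Put $v := f - \psi_U f$ and $Q := \sum_r |\wh{v}(r)|\chi_r$. Then
\begin{enumerate}
\item $\E_{x \in y+U} v(x)^2 \leq \eta M$ for every $y \in G$;
\item $\E_{x \in U} e^{\lambda Q(x)} \leq e^{\lambda^2\eta M/2}$ for every $\lambda \in \R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma \in \wh{U}$ let $a(\gamma) := \sum_{r \in \gamma}|\wh{v}(r)|$. Then $a(0) = 0$ and $\sum_\gamma a(\gamma) \leq M$. By diffuseness, $\sum_{\gamma \in S} a(\gamma) \leq \eta\dim\langle S\rangle$ for all $S \subseteq \wh{U}$, and in particular $a(\gamma) \leq \eta$. By \eqref{restrict} and Parseval's identity, the average in (1) is at most $\sum_\gamma a(\gamma)^2 \leq \eta M$.

For (2), Theorem \ref{edmonds} gives $a = \eta\sum_I p_I 1_I$, where the sets $I \subseteq \wh{U}$ are linearly independent and the weights $p_I > 0$ sum to $1$. Note that $\sum_I p_I|I| \leq M/\eta$. On $U$ we have $Q = \sum_\gamma a(\gamma)\chi_\gamma$, and for each $I$ the functions $\chi_\gamma$, $\gamma \in I$, are independent uniform signs. H\"older's inequality now yields
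\[ \E_{x \in U} e^{\lambda Q(x)} \leq \prod_I \Big(\E_{x \in U} \exp\Big(\lambda\eta\sum_{\gamma \in I}\chi_\gamma(x)\Big)\Big)^{p_I} \leq (\cosh \lambda\eta)^{M/\eta}, \]
and we finish with the inequality $\cosh t \leq e^{t^2/2}$.
\end{proof}

\begin{proposition}[Rounding an average]\label{round}
Let $f : G \to \Z$ have $\|f\|_A \leq M$, and suppose that $f$ is $\eta$-diffuse on $U$ with $\eta M \leq 1/100$. Then there is a function $g : G \to \Z$, constant on the cosets of $U$, such that
\[ \|g - \psi_U f\|_A \leq 1/10. \]
\end{proposition}

\begin{proof}
Let $v$ and $Q$ be as in Lemma \ref{subgauss}. Since $f$ is integer-valued,
\[ F := e^{2\pi i v} = e^{-2\pi i \psi_U f}. \]
The second expression shows that $F$ is constant on the cosets of $U$. Expanding the first, we deduce that
\[ F - 1 = \psi_U(F-1) = \sum_{m \geq 1}\frac{(2\pi i)^m}{m!}\psi_U(v^m). \]
For each $m \geq 1$ we have
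\[ \|\psi_U(v^m)\|_A \leq \sum_{r_1+\dots+r_m \in U^\perp}|\wh{v}(r_1)|\cdots|\wh{v}(r_m)| = \E_{x \in U} Q(x)^m. \]
Lemma \ref{subgauss} (2) therefore gives
\[ \|F-1\|_A \leq \E_{x \in U} e^{2\pi Q(x)} - 1 \leq e^{2\pi^2/100} - 1 < 1/4. \]
We may thus take the logarithm of $F$ by its power series, and define
\[ w := \frac{1}{2\pi i}\sum_{m \geq 1}\frac{(-1)^{m-1}}{m}(F-1)^m. \]
Then $\|w\|_A \leq \frac{1}{2\pi}\sum_{m \geq 1}4^{-m} < 1/10$, the function $w$ is constant on the cosets of $U$, and $e^{2\pi i w} = F$. So $g := \psi_U f + w$ satisfies $e^{2\pi i g} = 1$, which means that it is integer-valued.
\end{proof}

\section{Concentration on a coset}\label{sec-conc}

For $A \subseteq G$ let $E(A)$ be the number of solutions to $a_1 + a_2 = a_3 + a_4$ in $A$. We require two results from additive combinatorics. In both, $A$ is non-empty and $K \geq 2$.

The Balog--Szemer\'edi--Gowers theorem \cite[\S 2.5]{TV} states that if $E(A) \geq |A|^3/K$, then some $A' \subseteq A$ has $|A'| \geq K^{-C}|A|$ and $|A'+A'| \leq K^C|A'|$. The polynomial Freiman--Ruzsa theorem \cite[Theorem 1.2]{GGMT} states that if $|A+A| \leq K|A|$, then $A$ is covered by at most $2K^{12}$ cosets of a subgroup of size at most $|A|$. Applying the second result to the set provided by the first, we get the following.

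\begin{theorem}[Sets with large energy]\label{pfr}
Let $K \geq 2$, and let $A \subseteq G$ be non-empty with $E(A) \geq |A|^3/K$. Then there is a coset $W$ with $|W| \leq |A|$ and $|A \cap W| \geq K^{-C}|A|$.
\end{theorem}

The next result is our version of the concentration propositions in \cite{GS,San19}. Its losses are polynomial because $f$ is exactly integer-valued. We state it in terms of a parameter $B$ which may be much smaller than $\|f\|_A$; this will be important in \S\ref{sec-main}.

\begin{proposition}[Concentration on a coset]\label{conc}
There is an absolute constant $C_0 \geq 1$ with the following property. Let $f : G \to \Z$ be non-zero, put $\alpha := \|f\|_2^2$, and suppose that $B \geq 2$ satisfies
\begin{equation}\label{B}
\sum_r |\wh{f}(r)|^{3/2} \leq B\alpha^{1/2}.
\end{equation}
Then there is a coset $W$ such that
\[ B^{-C_0}\alpha \leq \mu(W) \leq \alpha \qquad \text{and} \qquad \E_{x \in W} f(x)^2 \geq B^{-C_0}. \]
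\end{proposition}

\emph{Remark.} By \eqref{integer}, condition \eqref{B} holds whenever $B \geq \|f\|_A$.

\begin{proof}
Parseval's identity and H\"older's inequality give
\[ \alpha = \sum_r|\wh{f}(r)|^2 \leq \Big(\sum_r|\wh{f}(r)|^{3/2}\Big)^{4/5}\Big(\sum_r|\wh{f}(r)|^4\Big)^{1/5}, \]
so that $\|\wh{f}\|_4^4 \geq \alpha^3B^{-4}$. We first discard the large values of $f$. Put $\lambda := 4B^2$, and write $f = f_1 + f_2$ with $f_2 := f1_{|f| > \lambda}$. By the Hausdorff--Young inequality,
\[ \|\wh{f_2}\|_4^4 \leq \big(\E|f_2|^{4/3}\big)^3 \leq (\lambda^{-2/3}\alpha)^3 = \alpha^3/(16B^4). \]
The triangle inequality then gives $\|\wh{f_1}\|_4^4 \geq \alpha^3/(16B^4)$. On the other hand, if $A$ is the support of $f$, then
\[ \|\wh{f_1}\|_4^4 = \E_{x,y,z \in G} f_1(x)f_1(y)f_1(z)f_1(x+y+z) \leq \lambda^4E(A)/|G|^3. \]
Hence $E(A) \geq 2^{-12}B^{-12}(\alpha|G|)^3 \geq B^{-24}(\alpha|G|)^3$.

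Now $|A| \leq \alpha|G|$ because $f$ is integer-valued, and $E(A) \leq |A|^3$. It follows that $E(A) \geq B^{-24}|A|^3$ and $\mu(A) \geq B^{-8}\alpha$. Let $W$ be the coset supplied by Theorem \ref{pfr}. Then $\mu(W) \leq \mu(A) \leq \alpha$ and $\mu(W) \geq \mu(A \cap W) \geq B^{-C}\alpha$. Finally $\E_{x \in W}f(x)^2 \geq |A \cap W|/|W| \geq B^{-C}$.
\end{proof}

\section{Reduction to low dimension}\label{sec-reduce}

We begin with a bound on the dimension of the support of a function with small spectral norm. Estimates of this kind are known consequences of Rudin's inequality (compare Konyagin and Shkredov \cite{KS}), and we include the proof for completeness.

\begin{lemma}[Dimension of the support]\label{dim}
Let $g : G \to \Z$ satisfy $\|g\|_A \leq M$ and $\sum_{y \in G}|g(y)| \leq N$, where $N \geq 1$. Then the support of $g$ spans a subgroup of dimension at most $8M^2\log(4N)$.
\end{lemma}

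\begin{proof}
Take linearly independent $y_1,\dots,y_d$ in the support, $d \geq 1$, and put $R(r) := \sum_i \operatorname{sgn}(g(y_i))\chi_r(y_i)$. For uniformly random $r$ this is a sum of $d$ independent uniform signs, so $\P(|R| > t) \leq 2e^{-t^2/2d}$ by Hoeffding's inequality. Since $|R| \leq d$ and $|\wh{g}| \leq N/|G|$, we have
\[ d \leq \sum_i|g(y_i)| = \sum_r \wh{g}(r)R(r) \leq tM + 2Nd\,e^{-t^2/2d} \]
for all $t > 0$. The choice $t^2 = 2d\log(4N)$ makes the last term equal to $d/2$, and the result follows.
\end{proof}

\begin{proposition}[Removing a low-dimensional piece]\label{split}
Let $M \geq 2$, and let $f : G \to \Z$ be non-zero with $\|f\|_A \leq M$. Then there are subgroups $U \leq V \leq G$ with $\dim(V/U) \leq M^C$, and a function $g : G \to \Z$ supported on $V$ and constant on the cosets of $U$, such that
\[ \|g\|_A \leq 2M \qquad \text{and} \qquad \|f-g\|_A \leq \|f\|_A - \tfrac12. \]
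\end{proposition}

\begin{proof}
Put $\alpha := \|f\|_2^2$. Proposition \ref{conc} with $B = M$ gives a coset $W$ of a subgroup $H$. Let $\eta := M^{-C_0-1}/100$, take $U \leq H$ from Lemma \ref{find}, and take $g$ from Proposition \ref{round}. Write $u := \psi_U f$ and $v := f - u$. Certainly $\|g\|_A \leq \|u\|_A + 1/10 \leq 2M$. The integer-valued functions $g$ and $f-g$ are uniformly within $1/10$ of $u$ and $v$ respectively, so
\begin{equation}\label{pointwise}
|g| \leq 2|u| \qquad \text{and} \qquad |f-g| \leq 2|v|
\end{equation}
at every point.

As $W$ is a union of cosets of $U$, Lemma \ref{subgauss} (1) and \eqref{pointwise} show that
\[ \E_{x \in W}(f(x)-g(x))^2 \leq 4\eta M < M^{-C_0} \leq \E_{x \in W}f(x)^2. \]
Therefore $g \neq 0$, and so $\|u\|_A \geq \|g\|_A - 1/10 \geq 9/10$. The transforms of $u$ and $v$ have disjoint supports, whence
\[ \|f-g\|_A \leq \|v\|_A + \tfrac{1}{10} = \|f\|_A - \|u\|_A + \tfrac{1}{10} \leq \|f\|_A - \tfrac12. \]

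Now regard $g$ as a function on $G/U$, which does not change its spectral norm. By \eqref{pointwise} we have $\|g\|_2^2 \leq 4\|u\|_2^2 \leq 4\alpha$, and so
\[ \sum_{y \in G/U}|g(y)| \leq \frac{\|g\|_2^2}{\mu(U)} \leq \frac{4\alpha\, 2^{M/\eta}}{\mu(H)} \leq 4M^{C_0}2^{M/\eta}. \]
Since $M/\eta \leq M^C$, Lemma \ref{dim} shows that the support of $g$ spans a subgroup $V/U$ of dimension at most $M^C$.
\end{proof}

\section{Restrictions of sparse functions}\label{sec-sparse}

By \eqref{restrict}, restricting to a coset adds Fourier coefficients together with signs that depend on the coset. It was observed in \cite{STV,TWXZ} that for boolean functions one can force some cancellation in this way. Here we obtain a constant amount of cancellation, on every coset but one, for any sufficiently sparse integer-valued function.

\begin{proposition}[Cancellation on all cosets but one]\label{sparse}
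There is an absolute constant $C_1 \geq 2$ with the following property. Let $f$, $\alpha$ and $B$ be as in Proposition \ref{conc}, and suppose that $\alpha \leq B^{-C_1}$. Then there is a proper subgroup $V < G$ of index at most $B^{C_1}$ such that
\[ \|f|_W\|_A \leq \|f\|_A - \tfrac{1}{20} \]
for all cosets $W$ of $V$, with at most one exception.
\end{proposition}

The first step is to find a constant amount of Fourier mass on a few cosets of a large subgroup.

\begin{lemma}[Locating Fourier mass]\label{mass}
Let $f$, $\alpha$ and $B$ be as in Proposition \ref{conc}, and put $K := B^{C_0+1}$. Then there are a subgroup $\Lambda \leq \wh{G}$ with $|\Lambda| \geq 1/\alpha$, and a union $R$ of cosets of $\Lambda$, such that
\[ |R| \leq 8K^8/\alpha \qquad \text{and} \qquad \sum_{r \in R}|\wh{f}(r)| \geq \tfrac12. \]
\end{lemma}

\begin{proof}
Let $W = y+H$ be given by Proposition \ref{conc}. Put $\Lambda := H^\perp$, $F := f|_W$ and $\beta := \|F\|_2^2$. Then $1/\alpha \leq |\Lambda| \leq B^{C_0}/\alpha$ and $\beta \geq 1/K$. By \eqref{restrict}, H\"older's inequality and \eqref{B},
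\[ \sum_{\gamma}|\wh{F}(\gamma)|^{3/2} \leq |\Lambda|^{1/2}\sum_r|\wh{f}(r)|^{3/2} \leq K. \]
So the set $S := \{\gamma : |\wh{F}(\gamma)| \geq 1/(4K^4)\}$ has at most $8K^7$ elements, and
\[ \sum_{\gamma \notin S}|\wh{F}(\gamma)|^2 \leq \frac{K}{2K^2} \leq \frac{\beta}{2}. \]
Thus $\sum_{\gamma \in S}|\wh{F}(\gamma)|^2 \geq \beta/2$. But $\|\wh{F}\|_\infty \leq \beta$ by \eqref{integer}, and therefore $\sum_{\gamma \in S}|\wh{F}(\gamma)| \geq 1/2$. In view of \eqref{restrict} we may take $R$ to be the union of the cosets $\gamma \in S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sparse}]
Set $C_1 := 16C_0 + 25$, and take $K$, $\Lambda$ and $R$ from Lemma \ref{mass}. For $S \subseteq \wh{G}$ write $a(S) := \sum_{r \in S}|\wh{f}(r)|$. Let $X$ be a random element of $R$ with
\[ \P(X = r) = |\wh{f}(r)|/a(R). \]
These probabilities are at most $2\alpha$, by \eqref{integer}. We write $\Ent$ for Shannon entropy to base $2$. If $\Gamma \leq \Lambda$, then the coset $X + \Gamma$ takes at most $|R|/|\Gamma|$ values, and so
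\[ \Ent(X \mid X+\Gamma) = \Ent(X) - \Ent(X+\Gamma) \geq \log_2\frac{|\Gamma|}{2\alpha|R|} \geq \dim\Gamma - \log_2(16K^8). \]

Let $d$ be the least integer greater than $2\log_2(16K^8)$. Then
\[ 2^d \leq 2^9K^{16} \leq B^{C_1} \leq 1/\alpha \leq |\Lambda|. \]
Hence $\Lambda$ has a subgroup $\Gamma$ of dimension $d$, and any such subgroup satisfies
\begin{equation}\label{entropy}
\Ent(X \mid X+\Gamma) > \tfrac12\dim\Gamma.
\end{equation}
Now fix a subgroup $\Gamma \leq \Lambda$ of least dimension satisfying \eqref{entropy}. It is non-zero, and $|\Gamma| \leq B^{C_1}$. We shall show that $V := \Gamma^\perp$ has the required property.

Let $y+V$ and $y'+V$ be two different cosets. The subgroup
\[ \Gamma' := \{r \in \Gamma : \chi_r(y+y') = 1\} \]
has index $2$ in $\Gamma$, so it fails \eqref{entropy}. By the chain rule,
\[ \Ent(X+\Gamma' \mid X+\Gamma) = \Ent(X \mid X+\Gamma) - \Ent(X \mid X+\Gamma') > \tfrac12. \]
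Each coset $\gamma$ of $\Gamma$ is the union of two cosets $\gamma'$, $\gamma''$ of $\Gamma'$. Put
\[ p := \sum_\gamma \min\big(\P(X \in \gamma'),\P(X \in \gamma'')\big) \leq \tfrac12. \]
The binary entropy function $h$ is concave, so $h(p) \geq \Ent(X+\Gamma' \mid X+\Gamma) > 1/2$. As $h$ is increasing on $[0,1/2]$ and $h(1/10) < 1/2$, we have $p > 1/10$. Consequently
\begin{equation}\label{overlap}
\sum_\gamma \min(a(\gamma'),a(\gamma'')) \geq p\,a(R) \geq \tfrac{1}{20}.
\end{equation}

Let $s'$ and $s''$ be the sums of $\wh{f}(r)\chi_r(y)$ over $r \in \gamma'$ and $r \in \gamma''$ respectively. The function $r \mapsto \chi_r(y+y')$ is constant on $\gamma'$ and on $\gamma''$, with opposite signs. So by \eqref{restrict} the Fourier coefficients of $f|_{y+V}$ and $f|_{y'+V}$ at $\gamma$ have moduli $|s'+s''|$ and $|s'-s''|$. Moreover
\[ |s'+s''| + |s'-s''| = 2\max(|s'|,|s''|) \leq 2a(\gamma) - 2\min(a(\gamma'),a(\gamma'')). \]
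Summing over $\gamma$ and using \eqref{overlap}, we obtain
\[ \|f|_{y+V}\|_A + \|f|_{y'+V}\|_A \leq 2\|f\|_A - \tfrac{1}{10}. \]
Thus no two cosets can both be exceptional.
\end{proof}

\section{The main argument}\label{sec-main}

When $f$ is not sparse we shall use an operation which discards some Fourier coefficients and doubles the others. On average this preserves the spectral norm, so we need a quantity which is more sensitive to it. Put $\theta := 1/C_1$, and define
\[ \rho(t) := \frac{t}{1+t^\theta}, \qquad \Phi(f) := \|f\|_A + \sum_r \rho(|\wh{f}(r)|). \]

\begin{lemma}[Properties of $\Phi$]\label{phi}
Let $f : G \to \R$.
\begin{enumerate}
\item We have $\|f\|_A \leq \Phi(f) \leq 2\|f\|_A$.
\item For each coset $W$ we have $\Phi(f) - \Phi(f|_W) \geq \|f\|_A - \|f|_W\|_A \geq 0$.
\item For each $t \geq 0$ we have $2\rho(t) - \rho(2t) \geq \frac{\theta}{6}\min(t,1)^{1+\theta}$.
\end{enumerate}
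\end{lemma}

\begin{proof}
Part (1) is clear. The function $\rho$ is increasing, since $1/\rho(t) = t^{-1} + t^{\theta-1}$. It is subadditive, since $\rho(t)/t$ is decreasing. Hence \eqref{restrict} gives
\[ \sum_\gamma\rho(|(f|_W)^\wedge(\gamma)|) \leq \sum_r\rho(|\wh{f}(r)|), \]
and (2) follows. For (3), we compute that
\[ 2\rho(t) - \rho(2t) = \frac{2(2^\theta-1)t^{1+\theta}}{(1+t^\theta)(1+2^\theta t^\theta)}. \]
The denominator is at most $6\max(t,1)^{2\theta}$, and $2^\theta - 1 \geq \theta/2$.
\end{proof}

Let $c := 2^{-C_1}\theta/12$, and note that $c \leq 1/20$.

\begin{lemma}[Inductive step]\label{step}
Let $n \geq 1$ and $M \geq 2$, and let $f : \F_2^n \to \Z$ be non-zero with $\|f\|_A \leq M$. Then there are integer-valued functions $f_0,f_1,\dots,f_k$, each on a space of dimension less than $n$, such that
\begin{enumerate}
\item $k \leq M^{C_1}$ and $\ell(f) \leq \ell(f_0) + \ell(f_1) + \dots + \ell(f_k)$;
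\item $\Phi(f_0) \leq \Phi(f)$, and $\Phi(f_i) \leq \Phi(f) - c$ for $1 \leq i \leq k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We distinguish two cases according to the size of
\[ \Sigma := \sum_r\min(|\wh{f}(r)|,1)^{1+\theta}. \]

Suppose first that $\Sigma \leq 2^{-C_1}$. Then $|\wh{f}(r)| < 1$ for all $r$, so $\Sigma = \sum_r|\wh{f}(r)|^{1+\theta}$ and $\alpha := \|f\|_2^2 \leq \Sigma \leq 2^{-C_1}$. Put
\[ B := \min(M,\alpha^{-\theta}). \]
Then $B \geq 2$ and $\alpha \leq B^{-C_1}$. Since $\|\wh{f}\|_\infty \leq \alpha$ and $\theta \leq 1/2$, we also have
\[ \sum_r|\wh{f}(r)|^{3/2} \leq \min\big(\alpha^{1/2}M,\ \alpha^{1/2-\theta}\Sigma\big) \leq B\alpha^{1/2}. \]
Proposition \ref{sparse} therefore applies. We take the $f_i$ to be the restrictions of $f$ to the cosets of $V$, with $f_0$ corresponding to the exceptional coset if there is one. Property (1) is immediate, and (2) follows from Lemma \ref{phi} (2).

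Suppose instead that $\Sigma > 2^{-C_1}$. Write $\F_2^n = \F_2^{n-1} \times \F_2$, and put $p(x) := f(x,0)$ and $q(x) := f(x,1)$. Then
\[ (p+q)^\wedge(r) = 2\wh{f}(r,0) \qquad \text{and} \qquad (p-q)^\wedge(r) = 2\wh{f}(r,1). \]
By Lemma \ref{phi} (3),
\[ \Phi(p+q) + \Phi(p-q) = 2\|f\|_A + \sum_{s \in \F_2^n}\rho(2|\wh{f}(s)|) \leq 2\Phi(f) - \frac{\theta\Sigma}{6} \leq 2\Phi(f) - 2c. \]
Choose $\sigma \in \{1,-1\}$ so that $f_1 := p - \sigma q$ has $\Phi(f_1) \leq \Phi(f) - c$. Let $f_0 := q$, so that $\Phi(f_0) \leq \Phi(f)$ by Lemma \ref{phi} (2). We have
\[ f(x,y) = \sigma^{y+1}f_0(x) + 1_{y=0}f_1(x). \]
Since $(x,y) \mapsto \sigma^{y+1}$ is a character up to sign, $\ell(f) \leq \ell(f_0) + \ell(f_1)$, and the lemma holds with $k = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowdim}]
Fix $M \geq 2$ and put $D := (2M)^{C_1}$. We prove by induction on $n$ that
\begin{equation}\label{claim}
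\ell(f) \leq (2+nD)^{\Phi(f)/c}
\end{equation}
for every integer-valued $f$, on a space of dimension at most $n$, with $\Phi(f) \leq 2M$.

On a space of dimension zero $f$ is a single integer, and $\ell(f) = |f| \leq \Phi(f) \leq 2^{\Phi(f)/c}$. For the inductive step we may assume that the dimension is exactly $n \geq 1$ and that $f \neq 0$. Then $t := \Phi(f)/c \geq 1$. Apply Lemma \ref{step} with $2M$ in place of $M$. The inductive hypothesis applies to every $f_i$, so with $Y := 2+(n-1)D$ we get
\[ \ell(f) \leq Y^t + DY^{t-1} = Y^{t-1}(Y+D) \leq (2+nD)^t. \]
This proves \eqref{claim}. If $\|f\|_A \leq M$ then $\Phi(f) \leq 2M$, and so
\begin{equation}\label{ellbound}
4\ell(f) \leq 4\big(2+n(2M)^{C_1}\big)^{2M/c} \leq ((n+1)M)^{CM},
\end{equation}
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{split} to $f$, then to $f-g$, and so on. Each remainder is integer-valued, and the spectral norm falls by at least $1/2$ each time. We therefore arrive at the zero function, and at a decomposition
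\[ f = g_1 + \dots + g_J, \qquad J \leq 2M. \]
Each $g_j$ comes from an integer-valued function on a space $V_j/U_j$ of dimension at most $M^C$, by pulling back to $V_j$ and extending by zero. That function has spectral norm at most $2M$. Hence $\ell(g_j) \leq M^{CM}$, by \eqref{ellbound} with $2M$ in place of $M$. It follows that $4\ell(f) \leq 8M \cdot M^{CM}$, and the theorem follows on enlarging $C$.
\end{proof}

\section{Concluding remarks}\label{sec-remarks}

The results of \cite{GS,San19} extend to functions which are only very close to being integer-valued. Proposition \ref{round} uses exact integrality, and we do not claim such an extension of Theorem \ref{main}.

We have no reason to think that the bound $M^{CM}$ is sharp. The lower bound recorded in \cite{San19} is only quadratic in $M$, and we do not know whether the truth is polynomial. One consequence of a polynomial bound can, however, be proved directly. If $f = \sum_{j \leq L}\pm 1_{H_j}$, then the mean of $f$ is a signed sum of $L$ powers of two. For this weaker conclusion a linear number of terms is enough. The proof uses alternating sums over random cubes, a device familiar from low-degree testing.

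\begin{proposition}[The mean has few binary digits]\label{mean}
If $f : G \to \Z$ has $\|f\|_A \leq M$, then $\wh{f}(0)$ is a sum of at most $21M$ numbers of the form $\pm 2^k$ with $k \in \Z$.
\end{proposition}

\begin{proof}
Choose $x,t_1,t_2,\ldots \in G$ independently and uniformly, and put
\[ m_j := 2^{-j}\sum_{\omega \in \{0,1\}^j}f(x+\omega_1t_1+\dots+\omega_jt_j). \]
Almost surely $m_j = \wh{f}(0)$ for all large $j$. In that case
\[ \wh{f}(0) = f(x) - \sum_{j \geq 1}2^{-j}D_j, \]
where $D_j := 2^j(m_{j-1}-m_j)$ is an integer. Fourier inversion gives
\[ D_j = 2^j\sum_r\wh{f}(r)\chi_r(x)1_{\Omega(r,j)}. \]
Here $\Omega(r,j)$ is the event that $j$ is the first index with $\chi_r(t_j) = -1$, which has probability at most $2^{-j}$.

Let $Z_j$ be the contribution to $D_j$ from those $r$ with $2^j|\wh{f}(r)| \leq 1$, and put
\[ Y_j := \sum_{r \,:\, 2^j|\wh{f}(r)| > 1}\big(2^j|\wh{f}(r)|\big)^{1/2}1_{\Omega(r,j)}. \]
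The number $b(D)$ of ones in the binary expansion of $|D|$ is at most $\min(D^2,2|D|^{1/2})$. If $Y_j = 0$ then $b(D_j) \leq Z_j^2$. Otherwise $Y_j \geq 1$ and $b(D_j) \leq 2Y_j + 2|Z_j|^{1/2}$. In both cases $b(D_j) \leq 4Y_j + 2Z_j^2$. Summing geometric series, and using orthogonality in $x$ for the second estimate, we find that
\begin{align*}
\sum_j\E Y_j &\leq \sum_r|\wh{f}(r)|^{1/2}\sum_{j \,:\, 2^j|\wh{f}(r)| > 1}2^{-j/2} \leq 4M, \\
\sum_j\E Z_j^2 &\leq \sum_r\ \sum_{j \,:\, 2^j|\wh{f}(r)| \leq 1}2^j|\wh{f}(r)|^2 \leq 2M.
\end{align*}
Also $b(f(x)) \leq |f(x)| \leq M$. So $b(f(x)) + \sum_j b(D_j)$ has expectation at most $21M$, and some outcome gives the required representation.
\end{proof}

Sanders \cite{San07} proved that a set $A$ with $|\mu(A) - 1/3| \leq \epsilon$ has $\|1_A\|_A \gg \log\log(1/\epsilon)$. He conjectured the bound $\|1_A\|_A \gg \log(1/\epsilon)$, and showed that it would be best possible \cite[Conjecture 1.3]{San07}. Proposition \ref{mean} confirms this conjecture in $\F_2^n$. Indeed, let $\|\cdot\|_{\R/\Z}$ be the distance to the nearest integer. Since $\sum_{j \geq 0}\|2^{j+k}\|_{\R/\Z} \leq 1$ for each $k \in \Z$, the proposition gives
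\[ \sum_{j \geq 0}\|2^j\mu(A)\|_{\R/\Z} \leq 21\|1_A\|_A. \]
Every term with $2^j\epsilon \leq 1/6$ is at least $1/6$, because $\|2^j/3\|_{\R/\Z} = 1/3$. Therefore
\[ \|1_A\|_A \geq \frac{1}{126}\log_2\frac{1}{6\epsilon}. \]

\end{document}
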